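\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Sp}{\mathbf{S}}
\newcommand{\FF}{\mathscr{F}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Int}{int}
\numberwithin{equation}{section}

\begin{document}

\title[Line Arrangements, Mn\"ev Theorem and Anosov Representations]{Line Arrangements, Mn\"ev Theorem\\ and Anosov Representations}
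\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Barbot, Lee and Val\'erio deformed the Pappus representations of Schwartz into Anosov representations of a virtually free group into $\PGL(3,\RR)$. This raises the question of the global shape of the space of such representations. We show that, for free groups, every shape occurs: each finite connected simplicial complex is homotopy equivalent to a connected component of the space of conjugacy classes of Anosov representations of a free group into $\PGL(3,\RR)$. We also construct Anosov representations whose actions on their domains of discontinuity are smoothly conjugate, but which cannot be deformed into each other through Anosov representations, even on a subgroup of finite index. Two basic conclusions of the Ahlfors--Bers theory of Kleinian groups therefore fail in $\PGL(3,\RR)$.
\end{abstract}

\maketitle

\section{Introduction}

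The subject of this paper is the global topology of the space of Anosov representations. These representations were introduced by Labourie \cite{Lab} and Guichard--Wienhard \cite{GW}, and they play in higher rank the role of convex cocompact Kleinian groups. We work with $G=\PGL(3,\RR)\simeq\SL(3,\RR)$. The Anosov representations of a hyperbolic group $\Gamma$ form an open subset $\Hom_A(\Gamma,G)$ of $\Hom(\Gamma,G)$, and we set:
$$\XX(\Gamma)=\Hom_A(\Gamma,G)/G$$

For torsion-free convex cocompact Kleinian groups, the corresponding space is described by the work of Ahlfors, Bers, Kra, Marden and Maskit (see Canary--McCullough \cite{CM}). Each component is the quotient of a Teichm\"uller space by a group acting freely, so it is aspherical. Moreover, the component of a representation is determined by the marked oriented topological type of its quotient manifold.

Several results point to a similar picture in $G$. The Hitchin component of a closed surface group is a cell (Hitchin \cite{Hit}). Lee--Lee--Stecker \cite{LLS} showed that the Anosov representations of a triangle reflection group form finitely many intervals. Barbot--Lee--Val\'erio \cite{BLV} obtained Anosov representations of the modular group by deforming the representations that Schwartz \cite{S93} had built from Pappus Theorem, and Schwartz \cite{S26} recently proved that the resulting component is an open $3$-cell. There is also a substitute for the quotient manifold: each Anosov representation $\rho$ acts properly and cocompactly on a canonical open subset $\Omega_\rho$ of the flag variety. Topological invariants have been used to distinguish components of Anosov representations (Guichard--Wienhard \cite{GW10}, Stecker--Treib \cite{ST}), and Barbot \cite{Bar} raised the question of connectedness for surface groups.

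We prove that this picture breaks down completely for free groups. Let $F_n$ be the free group of rank $n$.

\begin{theorem}\label{thm:main}
Let $K$ be a non-empty finite simplicial complex. For every large enough $n$, there exists a union $\cA$ of connected components of $\XX(F_n)$ such that:
\begin{enumerate}
\item The space $\cA$ is homotopy equivalent to $K$.
\item The closed $3$-manifolds $\Omega_\rho/F_n$, for $\rho\in\cA$, are all homeomorphic.
\end{enumerate}
\end{theorem}

If $K$ is connected, then $\cA$ is a single component. For instance, every finitely presented group is the fundamental group of a component of Anosov representations. The case when $K$ is disconnected leads to the following:

\begin{theorem}\label{thm:main2}
For every $N\geq 2$, there exist an integer $n$ and Anosov representations $\rho_1,\dots,\rho_N$ of $F_n$ into $G$ such that, for all $a\neq b$:
\begin{enumerate}
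\item There is an $F_n$-equivariant diffeomorphism $\Omega_{\rho_a}\to\Omega_{\rho_b}$.
\item For every subgroup $\Gamma$ of finite index in $F_n$, the restrictions of $\rho_a$ and $\rho_b$ lie in different components of $\XX(\Gamma)$.
\end{enumerate}
\end{theorem}

The source of this behavior is the universality theorem of Mn\"ev \cite{Mn} for line arrangements. Kapovich--Millson \cite{KM} were the first to transfer Mn\"ev's ideas to representation varieties; in their work, the incidences of an arrangement become relations in a group. Here there is no relation: $\Hom(F_n,G)=G^n$ is a connected manifold, and all the topology is created by the Anosov condition. The closest earlier work in this respect is that of Avila--Bochi--Yoccoz \cite{ABY}, who studied the components of uniformly hyperbolic tuples in $\SL(2,\RR)$ by means of invariant cones.

Our proof has two parts. We first replace an arrangement by a configuration of pairwise transverse flags, of which we only remember on which side of each line each point lies. We show that this can be done without changing the homotopy type of the space of realizations. We then attach a generator of $F_n$ to each flag, and determine the homotopy type of the \emph{whole} corresponding set of Anosov representations. The main point is that, for the configurations we use, raising the generators to a real power $t\geq1$ preserves the Anosov property.

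In Section \ref{sec:arr}, we state Mn\"ev Theorem. In Section \ref{sec:patterns}, we pass from arrangements to flags. Section \ref{sec:anosov} collects the facts we need on Anosov representations and Hilbert metrics. In Section \ref{sec:new}, we define our representations, and in Section \ref{sec:powers}, we compute the homotopy type of the space they form. In Section \ref{sec:domain}, we compare their domains of discontinuity and finish the proofs of both theorems.

\section{A short review on line arrangements}\label{sec:arr}

Let $V=\RR^3$. We denote by $\Sp(V)$ the sphere of rays of $V$, and we use the same letter for a ray and for a vector spanning it. An element $\ell$ of $\Sp(V^*)$ defines a line of $\PP(V)$, and also a great circle of $\Sp(V)$ with a positive side.

An \emph{arrangement} is a tuple $(\ell_1,\dots,\ell_m)$ in $\Sp(V^*)$ with $m\geq4$. It is \emph{simple} if any three of its elements are linearly independent. Its \emph{type} is the set
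$$\tau=\{\,(\sgn\ell_1(v),\dots,\sgn\ell_m(v))\mid v\in V\,\}\cap\{-1,1\}^m$$
whose elements correspond to the chambers cut out on $\Sp(V)$. There are at most $m^2-m+2$ chambers, with equality if and only if the arrangement is simple. The type of a simple arrangement carries the same information as its oriented matroid, and it determines the cell decomposition of $\Sp(V)$ up to isomorphism (see Bj\"orner et al.\ \cite{OM}).

For such a type $\tau$, let $\cR(\tau)$ be the space of arrangements of type $\tau$ modulo $\GL(V)$. The type determines the signs in the linear relation between $\ell_1,\dots,\ell_4$, up to a global sign. Hence each class has a unique \emph{normalized} representative, in which $\ell_1,\dots,\ell_4$ are four rays fixed in advance.

\begin{theorem}[Mn\"ev \cite{Mn}; see also Shor \cite{Shor} and {\cite[Section 8.6]{OM}}]\label{thm:mnev}
For every non-empty finite simplicial complex $K$, there is a simple arrangement whose type $\tau$ is such that $\cR(\tau)$ is homotopy equivalent to $K$.
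\end{theorem}

We will use the following standard fact several times.

\begin{lemma}\label{lem:convex}
Let $U$ be an open subset of a vector bundle over a manifold $B$. If every fiber of $U\to B$ is convex and non-empty, then $U\to B$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
A partition of unity provides a section, and $U$ retracts onto it along segments in the fibers.
\end{proof}

\section{From arrangements to configurations of flags}\label{sec:patterns}

\subsection{Patterns}

\begin{definition}
A \emph{pattern} is a matrix $E=(e_{ij})$ with entries in $\{-1,0,1\}$, with exactly one zero in each column and at least one zero in each row. A \emph{realization} of $E$ is a family of lines $\ell_i\in\Sp(V^*)$ and points $p_j\in\Sp(V)$ such that:
$$\sgn\ell_i(p_j)=e_{ij}$$
The pattern is \emph{framed} if, in all its realizations, $(\ell_1,\dots,\ell_4)$ is a simple arrangement of one and the same type. It is a \emph{flag pattern} if it is square and its zeros are on the diagonal.
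\end{definition}

For a framed pattern, let $\cR(E)$ be the space of realizations modulo $\GL(V)$, which we identify with the space of normalized realizations. It is a manifold, because each point is required to lie on only one line. A realization of a flag pattern is a family of oriented flags $(p_i,\ell_i)$ which are pairwise \emph{transverse}: $\ell_i(p_j)\neq0$ for $i\neq j$.

We now describe two operations that do not change the homotopy type of $\cR(E)$.

\subsection{Adding a twin}

Let $E$ be a framed pattern. Choose a zero entry $e_{ij}$, a row $i'\neq i$ and a sign $\eta=\pm1$. We form a new pattern $E'$ by adding a line $\tilde\ell$ and a point $\tilde p$, subject to $\tilde\ell(\tilde p)=0$ and to:
\begin{align}
\sgn\ell_h(\tilde p)&=\begin{cases} e_{hj}&\text{if } h\neq i\\ \eta&\text{if } h=i\end{cases}\label{eq:twinp}\\
\sgn\tilde\ell(p_k)&=\begin{cases} e_{ik}&\text{if } e_{ik}\neq0\\ -\eta\, e_{i'j}\,e_{i'k}&\text{if } e_{ik}=0\end{cases}\label{eq:twinl}
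\end{align}
We call $(\tilde p,\tilde\ell)$ a \emph{twin} of $(p_j,\ell_i)$ of sign $\eta$. Starting from any realization of $E$, these conditions are satisfied by
\begin{equation}\label{eq:model}
\tilde\ell=\ell_i-s\,\eta\, e_{i'j}\,\ell_{i'}\qquad(s>0\text{ small})
\end{equation}
together with a point $\tilde p$ of $\tilde\ell$ close to $p_j$. The important feature of a twin is that \emph{$\ell_i(\tilde p)$ and $\tilde\ell(p_j)$ have opposite signs}.

\begin{lemma}\label{lem:twin}
The pattern $E'$ is framed. The forgetful map $\cR(E')\to\cR(E)$ is a surjective homotopy equivalence with path-connected fibers.
\end{lemma}

\begin{proof}
The first assertion is clear. Represent each realization of $E$ by unit vectors and covectors. Let $P\subset V$ and $Q\subset V^*$ be the sets of solutions of \eqref{eq:twinp} and \eqref{eq:twinl}. They are non-empty open convex cones, and:
$$P+\RR_{\geq0}\,p_j\subset P,\qquad Q+\RR_{\geq0}\,\ell_i\subset Q$$
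Let $U\subset\cR(E)\times V\times V^*$ be the open set with fibers $P\times Q$. By Lemma \ref{lem:convex}, the projection $U\to\cR(E)$ is a homotopy equivalence.

For $(\tilde p,\tilde\ell)\in P\times Q$, set:
$$a=\max\Big(0,-\frac{\tilde\ell(\tilde p)}{\tilde\ell(p_j)}\Big),\qquad b=\max\Big(0,-\frac{\tilde\ell(\tilde p)}{\ell_i(\tilde p)}\Big)$$
The two denominators have opposite signs. Thus exactly one of $a$, $b$ is non-zero if $\tilde\ell(\tilde p)\neq0$, and both vanish otherwise. In all cases $(\tilde\ell+b\ell_i)(\tilde p+ap_j)=0$. Therefore
$$(\tilde p,\tilde\ell)\longmapsto(\tilde p+u\,a\,p_j,\ \tilde\ell+u\,b\,\ell_i),\qquad 0\leq u\leq1,$$
is a fiberwise deformation retraction of $U$ onto the subset where $\tilde\ell(\tilde p)=0$. This subset is $\cR(E')\times\RR_{>0}^2$, and the lemma follows.
\end{proof}

\subsection{Erasing a point}

\begin{lemma}\label{lem:erase}
Let $E'$ be a pattern obtained from a framed pattern $E$ by deleting a column. Assume that every realization of $E'$ extends to a realization of $E$. Then $E'$ is framed, and the forgetful map $\cR(E)\to\cR(E')$ is a homotopy equivalence.
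\end{lemma}

\begin{proof}
The possible positions of the deleted point form a non-empty open convex cone in the kernel of one of the $\ell_i$. Apply Lemma \ref{lem:convex}.
\end{proof}

\subsection{Universality of flag patterns}

The idea of recording an arrangement in a matrix of signs comes from the study of sign rank (see Bhangale--Kopparty \cite{BK}). The second step below is inspired by the way incidences are removed in the proofs of Theorem \ref{thm:mnev}.

\begin{proposition}\label{pro:flags}
Let $\tau$ be the type of a simple arrangement. For every large enough $n$, there is a framed flag pattern $E$ of size $n$ such that $\cR(E)$ is homotopy equivalent to $\cR(\tau)$.
\end{proposition}

\begin{proof}
\emph{Step 1: one point on each edge.} Whenever two elements of $\tau$ differ in exactly one entry, replace this entry by $0$. We get the sign vectors of the edges of the arrangement. Let $E_0$ be the pattern with $m$ rows having these vectors as columns.

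Every arrangement of type $\tau$ extends to a realization of $E_0$: a segment joining two adjacent chambers meets the edge between them. Conversely, consider any realization of $E_0$. Moving each of its points off its line, to either side, we see that the type of $(\ell_1,\dots,\ell_m)$ contains $\tau$. As $\tau$ has the largest possible number of elements, this type is $\tau$. So $E_0$ is framed, and $\cR(E_0)\to\cR(\tau)$ is a homotopy equivalence by Lemma \ref{lem:convex}.

\emph{Step 2: one point on each line.} Suppose that a line $\ell$ of a framed pattern carries at least two points, and let $p$ be one of them. Add a twin $(q_+,k_+)$ of $(p,\ell)$ of sign $+1$, and then a twin $(q_-,k_-)$ of $(p,\ell)$ of sign $-1$. In the resulting pattern, $q_+$ and $q_-$ have the same sign as $p$ with respect to every old line other than $\ell$, and:
\begin{gather*}
\ell(q_+)>0,\qquad k_+(p)<0,\qquad k_+(q_-)<0\\
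\ell(q_-)<0,\qquad k_-(p)>0,\qquad k_-(q_+)>0
\end{gather*}
Now delete the column of $p$. Given a realization of the remaining pattern, choose $\alpha,\beta>0$ so that $p=\alpha q_++\beta q_-$ lies on $\ell$. This point has the required signs with respect to the old lines. Moreover, $k_+(p)=\beta k_+(q_-)<0$ and $k_-(p)=\alpha k_-(q_+)>0$. Hence Lemma \ref{lem:erase} applies.

These three operations do not change the homotopy type. They remove one point from $\ell$, and they create two lines carrying one point each. After finitely many repetitions, every line carries exactly one point, and reordering the columns gives a framed flag pattern. Finally, adding a twin to a flag pattern increases its size by one.
\end{proof}

Given a framed flag pattern $E$ of size $n$, add to each of its flags $(p_i^+,\ell_i^+)$ a twin $(p_i^-,\ell_i^-)$ of sign $-1$. We obtain the \emph{double} $\hat E$ of $E$. Its conditions are $\ell_i^+(p_i^+)=\ell_i^-(p_i^-)=0$ and:
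\begin{equation}\label{eq:double}
\sgn\ell_i^\pm(p_j^\pm)=e_{ij}\ \text{ for } i\neq j,\qquad \ell_i^-(p_i^+)>0>\ell_i^+(p_i^-)
\end{equation}
In such formulas, the two signs $\pm$ are independent. By Lemma \ref{lem:twin}, the map $\cR(\hat E)\to\cR(E)$ is a homotopy equivalence.

\section{Anosov representations}\label{sec:anosov}

\subsection{Definition and properties}

We identify $G$ with $\SL(V)$, and denote by $\sigma_1\geq\sigma_2\geq\sigma_3$ the singular values. Let $\FF\subset\PP(V)\times\PP(V^*)$ be the flag variety. The \emph{bouquet} $B(x)$ of a flag $x$ is the set of flags having the same point or the same line as $x$; it is a union of two circles.

Let $\Gamma$ be a finitely generated free group with word length $|\cdot|$. By Kapovich--Leeb--Porti \cite{KLP2} and Bochi--Potrie--Sambarino \cite{BPS}, the following is equivalent to the original definition.

\begin{definition}
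A representation $\rho:\Gamma\to G$ is \emph{Anosov} if there is $c>0$ such that $\frac{\sigma_1}{\sigma_2}(\rho(\gamma))\geq c\,e^{c|\gamma|}$ for every $\gamma\in\Gamma$.
\end{definition}

We will use the following facts (see \cite{BPS,GGKW,GW,KLP1}).
\begin{enumerate}
\item[(A1)] Being Anosov is an open condition. If $\rho$ is Anosov and $\gamma\neq1$, then $\rho(\gamma)$ is \emph{loxodromic}: its eigenvalues are real with distinct moduli.
\item[(A2)] There is a continuous equivariant map $(\varphi,\varphi^*):\partial\Gamma\to\FF$. It sends the attracting point of $\gamma$ to the attracting flag of $\rho(\gamma)$, and distinct points to transverse flags.
\item[(A3)] If $\gamma_k\to x$ and $\gamma_k^{-1}\to y$, with $x,y\in\partial\Gamma$, then $\rho(\gamma_k)$ converges to the constant map $\varphi(x)$, locally uniformly on the complement of the line $\varphi^*(y)$ in $\PP(V)$.
\item[(A4)] Let $\Omega_\rho\subset\FF$ be the complement of the bouquets of the flags $(\varphi(x),\varphi^*(x))$, $x\in\partial\Gamma$. Then $\Omega_\rho/\Gamma$ is a closed $3$-manifold, whose homeomorphism type is locally constant in $\rho$ \cite[Theorem 9.12]{GW}.
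\end{enumerate}

\subsection{Hilbert metrics}

Let $O\subset V$ be a closed convex cone with non-empty interior and containing no line. Write $u\leq v$ when $v-u\in O$. The \emph{Hilbert metric} on $\PP(\Int O)$ is:
$$d(u,v)=\min\{\,\log(b/a)\mid a,b>0,\ au\leq v\leq bu\,\}$$
It is proper and locally equivalent to the angular metric, and it is bounded below by a constant multiple of the angular metric. We need the theorem of Birkhoff \cite{Bir}: if an invertible linear map sends one such cone into another, then it is $\tanh(\Delta/4)$-Lipschitz for the Hilbert metrics, where $\Delta\in[0,\infty]$ is the diameter of the image.

\section{The representations associated to a flag pattern}\label{sec:new}

In this section and the next, $E$ is a framed flag pattern of size $n$. Let $\gamma_1,\dots,\gamma_n$ be a basis of $F_n$. For a representation $\rho$, we write $g_i=\rho(\gamma_i)$.

\subsection{The space $\cL(E)$}

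Let $\cL(E)$ be the space of conjugacy classes of representations such that:
\begin{itemize}
\item each $g_i$ is loxodromic with positive eigenvalues;
\item the attracting and repelling flags of the $g_i$ have lifts $(p_i^+,\ell_i^+)$ and $(p_i^-,\ell_i^-)$ which realize $\hat E$.
\end{itemize}
This is an open subset of $\Hom(F_n,G)/G$. The conditions \eqref{eq:double} determine the lifts up to changing all their signs at once, which is the action of $-\mathrm{Id}\in\GL(V)$. An element of $G$ with eigenvalues $\lambda_1>\lambda_2>\lambda_3>0$ is determined by its attracting and repelling flags and by the positive numbers $\log(\lambda_1/\lambda_2)$ and $\log(\lambda_2/\lambda_3)$. All these data can be prescribed, provided the two flags are transverse. Therefore:
\begin{equation}\label{eq:L}
\cL(E)\cong\cR(\hat E)\times\RR_{>0}^{2n}
\end{equation}

The projections onto the first and the last eigenline of $g_i$, along the other eigenlines, are:
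\begin{equation}\label{eq:proj}
\pi_i^+(v)=\frac{\ell_i^-(v)}{\ell_i^-(p_i^+)}\,p_i^+,\qquad \pi_i^-(v)=\frac{\ell_i^+(v)}{\ell_i^+(p_i^-)}\,p_i^-
\end{equation}
By \eqref{eq:double}, the first denominator is positive and the second is negative.

\subsection{Chains}

Let $\rho\in\cL(E)$. For $i\neq j$ and a non-zero integer $k$, set:
$$T_{ij}^k=\sgn(k)\,e_{ij}\,g_i^k$$
A \emph{chain of length $r$ from $j$ to $i$} is a product
$$T=T_{i_1i_2}^{k_1}\,T_{i_2i_3}^{k_2}\cdots T_{i_rj}^{k_r}\qquad\text{with } i_1=i.$$
We regard the identity as the chain of length $0$ from $i$ to $i$. Up to sign, $T$ is the image under $\rho$ of the reduced word $\gamma=\gamma_{i_1}^{k_1}\cdots\gamma_{i_r}^{k_r}$, and every element of $F_n$ arises in this way.

\begin{definition}
Let $\cA(E)$ be the set of Anosov elements of $\cL(E)$ such that
\begin{equation}\label{eq:star}
e_{hi}\,\ell_h^\pm(Tp_j^\pm)>0
\end{equation}
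for all $i,j$, every chain $T$ from $j$ to $i$, and every $h\neq i$.
\end{definition}

Let $\partial_i\subset\partial F_n$ be the set of infinite reduced words beginning with $\gamma_i$ or $\gamma_i^{-1}$. These sets form a partition of $\partial F_n$ into compact subsets.

\begin{lemma}\label{lem:components}
The set $\cA(E)$ is a union of connected components of $\XX(F_n)$.
\end{lemma}

\begin{proof}
Consider a path of Anosov representations starting in $\cA(E)$. By (A1), the eigenvalues of the $g_i$ stay positive, and we can follow the lifts of their flags by continuity. The numbers in \eqref{eq:double} do not vanish, by (A2). In \eqref{eq:star}, the line $\ell_h^\pm$ belongs to $\varphi^*(\partial_h)$ and the point $Tp_j^\pm$ belongs to $\varphi(\partial_i)$, so these numbers do not vanish either. Hence the path stays in $\cA(E)$. Since $\Hom_A(F_n,G)$ is a manifold, the lemma follows.
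\end{proof}

\subsection{A criterion with cones}

The next lemma is a variant of the cone criteria of \cite{ABY,BPS}.

\begin{lemma}\label{lem:criterion}
Let $\rho\in\cL(E)$. Assume that there are open convex cones $D_1,\dots,D_n$ in $V$ and an integer $r_0\geq1$ such that:
\begin{enumerate}
\item $p_i^\pm\in D_i$, and $e_{hi}\ell_h^\pm$ is positive on $\overline{D_i}\setminus\{0\}$ for every $h\neq i$;
\item every chain from $j$ to $i$ maps $D_j$ into $D_i$;
\item the chains of length $r_0$ from $j$ to $i$ all map $\PP(D_j)$ into a fixed compact subset of $\PP(D_i)$.
\end{enumerate}
Then $\rho\in\cA(E)$.
\end{lemma}

\begin{proof}
The inequalities \eqref{eq:star} follow from (1) and (2). It remains to see that $\rho$ is Anosov.

By (1), each $\PP(D_i)$ carries a Hilbert metric. Let $T$ be a chain of length $r$ from $j$ to $i$, let $\gamma$ be the associated word, and let $L$ be the Lipschitz constant of $T:\PP(D_j)\to\PP(D_i)$. We bound $L$ in two ways, with constants independent of $T$. By (2), (3) and Birkhoff's theorem, there is $\theta\in(0,1)$ such that:
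$$L\leq\theta^{\,r/r_0-1}$$
Next, for $a\neq b$, the compact set $\PP(\overline{D_b})$ is disjoint from the lines $\ell_a^\pm$. As $k\to\pm\infty$, its image under $g_a^k$ therefore shrinks exponentially fast to the point $p_a^\pm$ of $\PP(D_a)$. So there are $M\geq1$ and $c>0$ such that every $T_{ab}^k$ is $Me^{-c|k|}$-Lipschitz, and:
$$L\leq M^re^{-c|\gamma|}$$
Choose $\nu\in(0,1)$ with $\theta^{(1-\nu)/r_0}M^\nu\leq1$. Multiplying the first bound raised to the power $1-\nu$ by the second one raised to the power $\nu$, we get $L\leq\theta^{-1}e^{-\nu c|\gamma|}$.

Fix three independent unit vectors $v_1,v_2,v_3$ in $D_j$. By the last estimate, the angles between the $Tv_a$ are $O(e^{-\nu c|\gamma|})$. On the other hand, the $v_a\wedge v_b$ with $a<b$ form a basis of $\Lambda^2V$. Hence, for some $a<b$ and some constant $c'>0$:
$$\frac{\|Tv_a\wedge Tv_b\|}{\|Tv_a\|\,\|Tv_b\|}\geq c'\,\frac{\sigma_1(T)\sigma_2(T)}{\sigma_1(T)^2}$$
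The left-hand side is the sine of one of these angles. Thus $\frac{\sigma_1}{\sigma_2}(\rho(\gamma))$ grows exponentially with $|\gamma|$.
\end{proof}

\section{The homotopy type of the components}\label{sec:powers}

For $\rho\in\cL(E)$ and a real number $t>0$, let $\rho^t$ be the representation sending $\gamma_i$ to $g_i^t$. In terms of \eqref{eq:L}, the flags are unchanged and the second factor is multiplied by $t$. We show that this flow brings every element of $\cL(E)$ into $\cA(E)$, and that it never leaves $\cA(E)$ afterwards.

\subsection{Large powers}

\begin{lemma}\label{lem:large}
If $\rho\in\cL(E)$, then $\rho^t\in\cA(E)$ for every large enough $t$.
\end{lemma}

\begin{proof}
Let $D_i$ be a thin open convex cone around the cone spanned by $p_i^+$ and $p_i^-$. By \eqref{eq:double}, condition (1) of Lemma \ref{lem:criterion} holds. Let $v\in\overline{D_j}\setminus\{0\}$ and $i\neq j$. By \eqref{eq:proj}, the vector $e_{ij}\pi_i^+(v)$ is a positive multiple of $p_i^+$, and $-e_{ij}\pi_i^-(v)$ is a positive multiple of $p_i^-$. Hence, for $t$ large, the ray of $\sgn(k)e_{ij}g_i^{tk}v$ is close to $p_i^+$ or to $p_i^-$, uniformly in $v$ and in $k\neq0$. So Lemma \ref{lem:criterion} applies to $\rho^t$ with $r_0=1$.
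\end{proof}

\subsection{Invariant cones}

We now take an arbitrary $\rho\in\cA(E)$, which may be close to the boundary of the Anosov set. Define two closed convex cones for each $i$:
\begin{itemize}
\item $C_i$ is generated by the vectors $Tp_j^\pm$, where $j$ is arbitrary and $T$ is a chain from $j$ to $i$;
\item $O_i$ is the set where all the covectors $e_{hj}\,\ell_h^\pm\circ T$ are non-negative, where $j$ is arbitrary, $T$ is a chain from $i$ to $j$, and $h\neq j$.
\end{itemize}
Since chains can be concatenated, a chain from $j$ to $i$ maps $C_j$ into $C_i$ and $O_j$ into $O_i$.

\begin{lemma}\label{lem:cones}
The cone $O_i$ contains no line, and $C_i\setminus\{0\}\subset\Int O_i$. Moreover, $\PP(C_i)$ contains $\varphi(\partial_i)$, and $\PP(\Int O_i)$ is disjoint from every line $\varphi^*(y)$ with $y\notin\partial_i$.
\end{lemma}

\begin{proof}
Since $E$ is framed, three of the covectors $\ell_h^+$ with $h\neq i$ are independent. This gives the first assertion.

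The generators of $C_i$ represent a dense subset of $\varphi(\partial_i)$. The covectors defining $O_i$ represent a dense subset of $\varphi^*(\partial F_n\setminus\partial_i)$. By continuity, $\PP(C_i)$ contains $\varphi(\partial_i)$, and each $\varphi^*(y)$ with $y\notin\partial_i$ is represented by a non-zero covector which is non-negative on $O_i$. This proves the last sentence.

Let $v$ be a generator of $C_i$, and let $f$ be one of the covectors defining $O_i$. Then $f(v)>0$ by \eqref{eq:star}. By (A2) and compactness, we even have $f(v)\geq c\|f\|\,\|v\|$ with a uniform $c>0$. This inequality extends to all $v\in C_i$, whence $C_i\setminus\{0\}\subset\Int O_i$.
\end{proof}

Using the order defined by $O_i$, set for $s>0$:
$$U_i(s)=\{\,v\in V\mid u\leq v\leq e^su\ \text{ for some } u\in C_i\setminus\{0\}\,\}$$
This is a convex cone, and $\PP(U_i(s))$ is the closed $s$-neighborhood of $\PP(C_i)$ for the Hilbert metric of $O_i$. In particular, $\PP(U_i(s))$ is a compact subset of $\PP(\Int O_i)$. The definition gives:
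\begin{equation}\label{eq:U}
U_i(s)+C_i\subset U_i(s),\qquad T\,U_j(s)\subset U_i(s)\ \text{ for every chain $T$ from $j$ to $i$}
\end{equation}

\begin{lemma}\label{lem:r0}
There is $r_0\geq1$ such that every chain of length $r_0$ from $j$ to $i$ maps $U_j(1)$ into $U_i(1/2)$.
\end{lemma}

\begin{proof}
Otherwise, for some $i$ and $j$, there are chains from $j$ to $i$, of lengths tending to infinity, which do not have this property. After passing to a subsequence, the associated words converge to some $x\in\partial_i$, and their inverses converge to some $y\notin\partial_j$. By Lemma \ref{lem:cones}, the compact set $\PP(U_j(1))$ is disjoint from $\varphi^*(y)$. By (A3), its images converge uniformly to $\varphi(x)$, which is an interior point of $\PP(U_i(1/2))$. Since the images of $U_j(1)$ lie in $O_i$, they eventually lie in $U_i(1/2)$. This is a contradiction.
\end{proof}

\subsection{Real powers}

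\begin{proposition}\label{pro:powers}
If $\rho\in\cA(E)$ and $t\geq1$, then $\rho^t\in\cA(E)$.
\end{proposition}

\begin{proof}
We keep the cones defined by $\rho$. For $i\neq j$, set $S_{ij}^+=e_{ij}\pi_i^+$ and $S_{ij}^-=-e_{ij}\pi_i^-$. The covectors $e_{ij}\ell_i^\pm$ are non-negative on $O_j$. So by \eqref{eq:proj} and \eqref{eq:double}, \emph{both} maps $S_{ij}^\pm$ send $O_j$ into $C_i$.

Let $\lambda_1>\lambda_2>\lambda_3$ be the eigenvalues of $g_i$, let $k\neq0$, and put $w=(t-1)k$. Evaluating on the three eigenlines, we find:
$$g_i^{tk}=\lambda_2^{w}\,g_i^k+\lambda_1^k(\lambda_1^{w}-\lambda_2^{w})\,\pi_i^++\lambda_3^k(\lambda_3^{w}-\lambda_2^{w})\,\pi_i^-$$
If $k>0$, the coefficient of $\pi_i^+$ is non-negative and that of $\pi_i^-$ is non-positive. If $k<0$, it is the reverse. In both cases:
\begin{equation}\label{eq:key}
\sgn(k)\,e_{ij}\,g_i^{tk}=a\,T_{ij}^k+b^+S_{ij}^++b^-S_{ij}^-\qquad\text{with } a>0,\ b^\pm\geq0
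\end{equation}

Let $T'$ be a chain of $\rho^t$ from $j$ to $i$, and let $T$ be the chain of $\rho$ with the same indices and exponents. Expanding $T'$ by means of \eqref{eq:key}, we get $T'=a'T+S$. Here $a'>0$, and $S$ is a non-negative combination of products containing at least one factor $S^\pm$. Each of these products maps $O_j$ into $C_i$, and so does $S$.

By \eqref{eq:U}, it follows that $T'$ maps $U_j(1)$ into $U_i(1)$. If $T'$ has the length $r_0$ given by Lemma \ref{lem:r0}, it maps $U_j(1)$ into $U_i(1/2)$. Hence $\rho^t$ satisfies the hypotheses of Lemma \ref{lem:criterion} with $D_i=\Int U_i(1)$.
\end{proof}

\begin{theorem}\label{thm:equiv}
For every framed flag pattern $E$, the map $\cA(E)\to\cR(E)$ given by the attracting flags of the generators is a homotopy equivalence.
\end{theorem}

\begin{proof}
The open sets $\{\rho\in\cL(E)\mid\rho^t\in\cA(E)\}$ increase with $t$ by Proposition \ref{pro:powers}, and they cover $\cL(E)$ by Lemma \ref{lem:large}. So the flow $\rho\mapsto\rho^t$, $t\geq1$, pushes any compact subset of $\cL(E)$ into $\cA(E)$ in finite time, and it preserves $\cA(E)$. Thus the inclusion $\cA(E)\subset\cL(E)$ is a weak homotopy equivalence. Both spaces are manifolds, so it is a homotopy equivalence. We conclude with \eqref{eq:L} and Lemma \ref{lem:twin}.
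\end{proof}

Given $K$, let $\tau$ be as in Theorem \ref{thm:mnev}, let $E$ be as in Proposition \ref{pro:flags}, and take $\cA=\cA(E)$. By Lemma \ref{lem:components} and Theorem \ref{thm:equiv}, item (1) of Theorem \ref{thm:main} is proved.

\section{Comparison of the domains of discontinuity}\label{sec:domain}

In this section, $E$ is the flag pattern constructed from $\tau$ in Proposition \ref{pro:flags}. Two realizations of $E$ may lie in different components of $\cR(E)$. We show that they can nevertheless be joined if the lines are allowed to bend.

\subsection{Curved realizations}

Identify $\Sp(V)$ with the unit sphere. A \emph{curved realization} of a pattern consists of points $p_j\in\Sp(V)$ and odd smooth functions $f_i:\Sp(V)\to\RR$ such that:
\begin{itemize}
\item $0$ is a regular value of each $f_i$, and the zero sets are pairwise transverse circles;
\item $\sgn f_i(p_j)=e_{ij}$.
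\end{itemize}
A realization is a curved realization in which the $f_i$ are linear.

\begin{lemma}\label{lem:curved}
Any two normalized realizations of $E$ are joined by a smooth path of curved realizations.
\end{lemma}

\begin{proof}
We follow the construction of $E$, starting with $E_0$. Two simple arrangements of type $\tau$ define isomorphic cell decompositions of $\Sp(V)$, and the isomorphism commutes with the antipodal map. All crossings are transverse double points. Hence the isomorphism is induced by a diffeomorphism $\psi$ of $\Sp(V)$ which commutes with the antipodal map, and we may arrange that $\psi$ matches the marked points on the edges. It preserves the orientation, since it preserves the positive sides of $\ell_1,\ell_2,\ell_3$. Every diffeomorphism of $\PP(V)$ is isotopic to the identity, so $\psi$ is isotopic to the identity among diffeomorphisms commuting with the antipodal map. Transport the first realization by this isotopy. We reach functions with the same zero sets and the same signs as those of the second realization, and we finish by linear interpolation.

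Suppose that the statement holds for a pattern, and add a twin. Along a path of curved realizations, we use the analogue of \eqref{eq:model}: the function $f_i-s\eta e_{i'j}f_{i'}$, and a point of its zero set close to $p_j$. For $s$ small, this gives a path of curved realizations of the new pattern. Indeed, the new circle meets $\{f_i=0\}$ only where $f_i=f_{i'}=0$, so it does so transversely, and the other transversality conditions are open. The endpoints of the path are realizations. By Lemma \ref{lem:twin}, they can be joined to any realizations lying in the same fibers.

Finally, when a point is erased, we extend the two given realizations, join the extensions, and forget the point.
\end{proof}

We view $\FF$ as the space of tangent directions to $\PP(V)$, so that diffeomorphisms of $\PP(V)$ act on $\FF$.

\begin{lemma}\label{lem:Phi}
Let $x=(x_i)$ and $x'=(x_i')$ be normalized realizations of $E$, and let $k_i\in G$ send the oriented flag $x_i$ to the oriented flag $x_i'$. There is a diffeomorphism $\Phi$ of $\FF$ which coincides with $k_i$ on a neighborhood $W_i$ of $B(x_i)$, for every $i$.
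\end{lemma}

\begin{proof}
Join $x$ to $x'$ as in Lemma \ref{lem:curved}. At each time, we have closed curves $c_i$ in $\PP(V)$ with marked points $p_i\in c_i$. Consider the union of the directions at $p_i$ and of the directions tangent to $c_i$. These $n$ subsets of $\FF$ are pairwise disjoint, because the curves are transverse and $p_i\notin c_j$ for $i\neq j$. At the two ends of the path, they are the bouquets $B(x_i)$ and $B(x_i')$.

For each $i$, extend the motion of $(p_i,c_i)$ to an isotopy $\phi_{i,u}$ of $\PP(V)$, $0\leq u\leq1$, starting at the identity, and lift it to $\Sp(V)$. Write $x_i=(p_i,\ell_i)$. On the sphere, $k_i^{-1}\phi_{i,1}$ preserves the orientation, the point $p_i$ and the positive side of $\ell_i$. So its restriction to the line $\ell_i$ is isotopic to the identity relative to $p_i$, and it acts positively on the normal bundle. By the uniqueness of tubular neighborhoods, its germ along $\ell_i$ is isotopic to the identity through germs preserving $\ell_i$ and $p_i$.

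Concatenating, and passing to $\FF$, we get an isotopy of embeddings of a compact neighborhood $W_i$ of $B(x_i)$, from the inclusion to $k_i$. The images of the $n$ bouquets are pairwise disjoint at all times. The same holds for the $W_i$ if they are small enough. The isotopy extension theorem provides $\Phi$.
\end{proof}

\subsection{Construction of the conjugacy}

We use the following description of Schottky groups, due to Mion-Mouton \cite[Lemma 3.1 and Theorem D]{MM}. Let $g\in G$ be loxodromic with positive eigenvalues, and let $B^+$ and $B^-$ be the bouquets of its attracting and repelling flags. For $t$ large, there are handlebody neighborhoods $H^\pm$ of $B^\pm$ such that
\begin{equation}\label{eq:H}
g^t(\FF\setminus\Int H^-)=H^+
\end{equation}
and they can be chosen arbitrarily close to $B^\pm$ as $t\to\infty$. Suppose that each generator $g_i^t$ of a representation $\rho^t$ has such a pair $H_i^\pm$, and that the $2n$ handlebodies are pairwise disjoint. Then the complement of their interiors is a fundamental domain for $\Omega_{\rho^t}$, with side pairings $g_i^t:\partial H_i^-\to\partial H_i^+$.

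\begin{proposition}\label{pro:conj}
One can choose a representation in each component of $\cA(E)$ in such a way that their actions on their domains of discontinuity are all smoothly conjugate.
\end{proposition}

\begin{proof}
Choose a normalized realization in each of the finitely many components of $\cR(E)$. Let $x$ be one of them, and let $x'$ range over the others. For each $x'$, take $k_i$ and $\Phi$ as in Lemma \ref{lem:Phi}. We may use the same pairwise disjoint neighborhoods $W_i$ for all $x'$.

Write $x_i=(p_i,\ell_i)$. Choose $v\in V$ and $f\in V^*$ with $\ell_i(v)=f(p_i)=1$ and $f(v)=0$, and set:
$$x_i^-=(p_i-sv,\ \ell_i+sf)$$
This is an oriented flag. For $s>0$ small, $B(x_i^-)$ lies in the interior of $W_i$, and the families $(x_i,x_i^-)_i$ and $(x_i',k_ix_i^-)_i$ realize $\hat E$.

Let $g_i$ be loxodromic with positive eigenvalues, attracting flag $x_i$ and repelling flag $x_i^-$. The elements $g_i$ and $g_i'=k_ig_ik_i^{-1}$ define representations $\rho$ and $\rho'$ in $\cL(E)$. For $t$ large, $\rho^t$ and $\rho'^t$ belong to $\cA(E)$ by Lemma \ref{lem:large}. By Theorem \ref{thm:equiv}, they lie in the components corresponding to $x$ and $x'$.

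Increasing $t$, we find disjoint handlebodies $H_i^\pm\subset\Int W_i$ satisfying \eqref{eq:H} for $g_i^t$. The handlebodies $\Phi(H_i^\pm)=k_iH_i^\pm$ are pairwise disjoint, and they satisfy \eqref{eq:H} for $g_i'^t$. Hence $\Phi$ maps the fundamental domain of $\rho^t$ onto that of $\rho'^t$. Near $\partial H_i^-$, we have:
$$\Phi\circ g_i^t=k_i\,g_i^t=g_i'^t\,k_i=g_i'^t\circ\Phi$$
So the restriction of $\Phi$ to the fundamental domain extends to an equivariant diffeomorphism $\Omega_{\rho^t}\to\Omega_{\rho'^t}$.
\end{proof}

Together with (A4), Proposition \ref{pro:conj} gives item (2) of Theorem \ref{thm:main}, whose proof is now finished.

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Take for $K$ a set of $N$ points, so that $\cA(E)$ has $N$ components. Let $\rho_1,\dots,\rho_N$ be given by Proposition \ref{pro:conj}. Then item (1) holds.

Suppose that the restrictions of $\rho_a$ and $\rho_b$ to a subgroup $\Gamma$ of finite index lie in the same component of $\XX(\Gamma)$. Since $G$ is connected, they are joined by a path of Anosov representations of $\Gamma$. Choose $q\geq1$ such that every $\gamma_i^q$ belongs to $\Gamma$. Along the path, the attracting flags of the images of the $\gamma_i^q$ vary continuously, and they remain pairwise transverse by (A2). They define a path in $\cR(E)$ between the images of $\rho_a$ and $\rho_b$. By Theorem \ref{thm:equiv}, we get $a=b$.
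\end{proof}

\begin{remark}
Pappus Theorem is itself an obstruction to the existence of Anosov representations with prescribed signs. There is a simple arrangement of nine pseudolines, due to Ringel, which cannot be straightened because of Pappus Theorem (see \cite[Section 8.3]{OM}). Applied to its chambers, the construction of Section \ref{sec:patterns} produces a flag pattern $E$ which has curved realizations, but for which $\cR(E)$, and hence $\cA(E)$, is empty.
\end{remark}

\begin{remark}
The rank $n$ in Theorem \ref{thm:main} must grow with $K$, since $\cA$ is a manifold of dimension $8n-8$. Our construction uses the disconnectedness of $\partial F_n$ in an essential way, and it does not settle the connectedness question of Barbot \cite{Bar} for closed surface groups.
\end{remark}

\end{document}
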